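\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[totalwidth=160mm,totalheight=247mm]{geometry}
\setlist{noitemsep}
\setlist[enumerate]{label=(\arabic*)}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\inte}{int}
\DeclareTextFontCommand{\tdef}{\itshape\bfseries}

\title{\textbf{Markov partitions of toral automorphisms\\ into topological balls}}
\author{Claude}
\date{Autonomous unpublished manuscript}

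\begin{document}
\maketitle

\begin{abstract}
We prove that every hyperbolic automorphism of a torus, of any dimension, has arbitrarily fine Markov partitions in which each rectangle is the product of a tame unstable ball and a tame stable ball. Hence every Anosov diffeomorphism of a torus has Markov partitions into closed balls. In general, partitions into cells were known only for a suitable power of the map, by a theorem of Farrell and Jones. The construction repeatedly redraws a fixed tiling by three piecewise linear operations, which are applied only along a marker set.
\end{abstract}

\section{Introduction}

In 1967, Adler and Weiss coded the hyperbolic automorphisms of the two-dimensional torus by partitions into parallelograms~\cite{AW67}. Sinai and Bowen soon constructed such \emph{Markov partitions} in all dimensions~\cite{Sin68,Bow70}, by a limit process which gives little information on the shape of the rectangles. Some irregularity is unavoidable. Bowen proved that the boundaries are never piecewise smooth on $\T^3$~\cite{Bow78}, and Cawley showed that smooth partitions exist only for automorphisms that are essentially products of two-dimensional ones~\cite{Caw91}. See~\cite{Adl98} for a survey, and~\cite{HJ26} for the analogous result on expanding endomorphisms.

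These obstructions say nothing about the \emph{topology} of the rectangles, which has mostly been studied on examples. For certain Pisot automorphisms, explicit partitions are built from Rauzy fractals~\cite{IO93,Pra99}. Some of these fractals are discs, while others are disconnected or have holes~\cite{ST09,Lor16,JLL14}.

The best general result that we know of is due to Farrell and Jones: near a hyperbolic set of a diffeomorphism $f$, \emph{some power} $f^q$ has a Markov cell structure~\cite{FJ93} (see also~\cite{FJ79}). Intersecting $q$ iterates of a Markov partition for $f^q$ gives one for $f$, but there is no control on the intersection of cells with fractal boundaries. To our knowledge, it has remained open whether a hyperbolic toral automorphism \emph{itself} always has a Markov partition into balls.

In this article we show that it does, with no restriction on the dimension or on the eigenvalues (Theorem~\ref{theo:main}). Both factors of each rectangle are balls, and they are tamely embedded in the unstable and stable spaces.

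Several ingredients come from earlier work. Redrawing boundaries along finer and finer tilings is the method of~\cite{Sin68,FJ79,FJ93}, and of~\cite{PS01} for planar tilings. Splitting off small subtiles in order to control the topology of a tile is the technique of~\cite{JLL14}, where it serves to create holes. Our marker set is a topological tower of Bonatti and Crovisier~\cite{BC04}, with a boundary in general position as in~\cite{Lin95}. What has to be added is a redrawing rule whose complexity is bounded independently of the waiting times, and a way to make the unstable and stable redrawings fit together.

\paragraph{Outline}
Section~\ref{sect:prelim} reduces the problem to finding suitable rectangles that meet every orbit, and constructs the marker set. Section~\ref{sect:ops} introduces three operations on walls, which are iterated in Section~\ref{sect:redraw}. The main theorem is proved in Section~\ref{sect:main}. The strategy is as follows.
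\begin{itemize}
\item[(a)] Choose a set $D$ whose first $N$ iterates are disjoint, and which meets all orbits except finitely many periodic ones (Proposition~\ref{prop:marker}).
\item[(b)] Cover $D$ by a very fine standard tiling. Whenever the image of a tile passes over $D$, replace it there by a union of standard tiles, without changing its topology (Proposition~\ref{prop:regroup}). The limit is a tame ball (Proposition~\ref{prop:limit}).
\item[(c)] Do this in both directions of time. The products of the limits tile the core of $D$ (Proposition~\ref{prop:tile}).
\item[(d)] Add one rectangle for each exceptional periodic orbit, and take the levels of the first return tower (Proposition~\ref{prop:tower}).
\end{itemize}

\section{Preliminaries}
\label{sect:prelim}

\subsection{Rectangles and Markov partitions}

Let $A\in GL_n(\Z)$ be hyperbolic. We write $\R^n=E\times F$, where $E$ is the unstable space, of dimension $d$, and $F$ is the stable space, of dimension $e$. We fix an inner product with $E\perp F$ and a number $\lambda>1$ such that $|Ax|\geq\lambda|x|$ on $E$ and $|A^{-1}y|\geq\lambda|y|$ on $F$. Open balls are denoted by $B(x,t)$. We fix orthonormal coordinates in $E$ and $F$, and we cut $E$ and $F$ into coordinate \tdef{cubes} of diameter $1$, whose vertices form lattices $\Lambda_E$ and $\Lambda_F$.

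It is convenient to magnify the torus, and to work with $\R^n/\Gamma$ where $\Gamma=\varepsilon^{-1}\Z^n$ and $\varepsilon$ is small. Subsets of the torus and functions on it are identified with their lifts to $\R^n$. A locally finite collection of sets \tdef{tiles} a space if they cover it, are the closures of their interiors, and have pairwise disjoint interiors.

\begin{defi}
A \tdef{tame ball} of $E$ is the image of the closed unit ball under a homeomorphism of $E$, and likewise in $F$. A \tdef{ball rectangle} is a product $R=U\times S$ of tame balls $U\subset E$ and $S\subset F$. A \tdef{family} of ball rectangles is a $\Gamma$-invariant collection which is finite modulo $\Gamma$. It is a \tdef{Markov partition} if it tiles $\R^n$ and if, for any two members $R=U\times S$ and $R'=U'\times S'$,
\[
A(\inte R)\cap\inte R'\neq\emptyset\quad\Longrightarrow\quad U'\subset AU\ \text{ and }\ AS\subset S'.
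\]
\end{defi}

When the rectangles are small compared with $\Gamma$, they project to a Markov partition of the torus in the usual sense~\cite{Bow70}.

\subsection{First return towers}

\begin{prop}
\label{prop:tower}
Let $\cR$ be a family of ball rectangles with disjoint interiors. Suppose that
\begin{enumerate}
\item for all $U\times S$ and $R'$ in $\cR$ and all $k\geq1$, the sets $A^k(\partial U\times S)$ and $A^{-k}(U\times\partial S)$ are disjoint from $\inte R'$;
\item for some $k_0$, every point has an iterate of order between $1$ and $k_0$ in a member of $\cR$.
\end{enumerate}
Then there is a Markov partition into ball rectangles, whose factors are no larger in diameter than the largest factor in $\cR$.
\end{prop}

\begin{proof}
Call $(R,R',k)$ a \emph{passage} if $k\geq1$ and $A^k(\inte R)$ meets $\inte R'$. In that case (1) shows that $A^k\partial U$ misses the connected set $\inte U'$, so $U'\subset A^kU$. Symmetrically $A^kS\subset S'$. Hence the \emph{strip} $R\cap A^{-k}R'$ equals $A^{-k}U'\times S$. If the strips of $(R,R',k)$ and $(R,R'',j)$ share an interior point and $j<k$, then $(R'',R',k-j)$ is a passage, so the first strip lies in the second.

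Call a point \emph{generic} if its orbit avoids the boundaries of all members of $\cR$. Generic points are dense. By the above, if one generic point of a strip has first return time $k$ to $\bigcup\cR$, then all its generic points do. For each such passage $(R,R',k)$, consider the \emph{levels}
\[
A^{l-k}U'\times A^lS,\qquad 0\leq l<k.
\]
They form a family of ball rectangles. By (2), a generic point has a last visit to $\bigcup\cR$ at a time $\leq0$ and a first visit at a time $>0$, so it lies in exactly one level. Thus the levels tile $\R^n$. A level with $l<k-1$ is mapped onto the next one. The last one is mapped onto $U'\times A^kS\subset R'$, and the levels which meet $\inte R'$ are strips $A^{-k'}U''\times S'$ of $R'$. The Markov property follows.
\end{proof}

\subsection{Markers}

We need the following form of~\cite[Th\'eor\`eme~3.1]{BC04}. It is stated on the torus $\T^n=\R^n/\Z^n$.

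\begin{prop}
\label{prop:marker}
For every $N\geq1$ there exist a finite invariant set $\Pi\subset\T^n$, a smooth function $\psi:\T^n\to\R$ and $\delta\in(0,1/2)$ with the following properties.
\begin{enumerate}
\item The set $D=\{\psi\geq-\delta\}$ misses $\Pi$, satisfies $D\cap A^kD=\emptyset$ for $0<k<N$, and is a finite disjoint union of compact sets of diameter less than $1/10$ in the standard metric.
\item An orbit segment contained in $\{\psi\leq4\}$ has at most $2n$ terms in $\{|\psi|\leq\delta\}$.
\item The closed set $\Omega^+=\{\xi:\psi(A^k\xi)\leq4\text{ for all }k\geq1\}$ lies in finitely many compact pieces of stable leaves of points of $\Pi$. The same holds for the set $\Omega^-$ defined with $A^{-1}$ and for unstable leaves.
\end{enumerate}
\end{prop}

\begin{proof}
Call $\psi$ \emph{generic} if every orbit visits $\{\psi=0\}$ at most $n$ times. Generic functions form a residual set. Indeed, we may ask $\psi$ not to vanish at the countably many periodic points. Moreover, given $k_0<\dots<k_n$, on the open set where the points $A^{k_i}\xi$ are distinct the $n+1$ equations $\psi(A^{k_i}\xi)=0$ have no solution for a residual set of $\psi$, by transversality.

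Let $M=2N(n+1)$, and let $\Pi$ be the set of periodic points of period at most $M$. Let $O$ be an open neighbourhood of $\Pi$, so small that every orbit segment in $O$ follows a single orbit of $\Pi$ in linear charts. Cover $\T^n\setminus O$ by finitely many compact sets $V_1,V_2,\dots$ which miss $\Pi$, are disjoint from their first $M$ iterates, and whose iterates of order at most $M$ have diameter less than $1/20$.

Starting from $\psi_0=-1$, we construct generic functions $\psi_i$ such that $D_i=\{\psi_i\geq0\}$ has the properties in (1), and such that each $\xi\in V_1\cup\dots\cup V_i$ has $\psi_i(A^k\xi)>0$ for some $|k|\leq M$. Let $V$ be the compact set of points of $V_{i+1}$ for which this fails. For $\xi\in V$, at most $n$ of the points $A^k\xi$ with $|k|\leq M$ lie in $D_i$. So there is $j\in\{0,\dots,n\}$ such that
\[
A^k\xi\notin D_i\quad\text{whenever } |k-2Nj|<N .
\]
This condition is open, so $V$ is a union of compact sets $V^0,\dots,V^n$ such that it holds for the index $j$ on $V^j$. The set $D_i\cup\bigcup_jA^{2Nj}V^j$ has the properties in (1), and so does a small neighbourhood of it. Take for $\psi_{i+1}$ a generic function which is positive on the set and negative outside the neighbourhood.

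Let $\psi$ be a large multiple of the last $\psi_i$, so that every $\xi\notin O$ has $\psi(A^k\xi)>4$ for some $|k|\leq M$. Then (1) holds for small $\delta$. An orbit segment in $\{\psi\leq4\}$ lies in $O$, apart from its first and last $M$ terms. This gives (3). It also gives an integer $\ell$, valid for all small $\delta$, such that all terms but the first and last $\ell$ are too close to $\Pi$ to lie in $D$. By genericity and compactness, if $\delta$ is small then at most $n$ out of any $\ell$ consecutive terms of an orbit lie in $\{|\psi|\leq\delta\}$. This gives (2).
\end{proof}

\subsection{Piecewise linear topology}

We use the following standard facts from~\cite[Chapters~3 and~4]{RS72}. Manifolds may have boundary.
\begin{enumerate}[label=(F\arabic*)]
\item Let $f\geq0$ be affine on the simplices of a complex, and let $t>0$ be smaller than all positive values of $f$ at vertices. Then $\{f\leq t\}$ is a regular neighbourhood of $\{f=0\}$, and this remains true inside every subcomplex. A regular neighbourhood of a PL ball in a PL $m$-manifold is a PL $m$-ball.
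\item Removing from a PL ball a regular neighbourhood of a subpolyhedron of its boundary, and taking the closure, yields a PL ball.
\item Let $Q\subset E$ be a closed subset which is a PL $d$-manifold, and let $Y$ be a PL $d$-ball such that $Y\cap Q$ is a $(d-1)$-ball in $\partial Y\cap\partial Q$. Then $Q$ is mapped onto $Q\cup Y$ by a PL homeomorphism of $E$ supported in any given neighbourhood of $Y$.
\item Every PL $d$-ball in $E$ is tame.
\end{enumerate}

\section{Operations on walls}
\label{sect:ops}

In this section we work in $E$, and \emph{periodic} means invariant under $\Lambda_E$. A \tdef{wall set} $K$ is a locally finite union of compact convex polytopes of dimension $d-1$. A \tdef{$K$-region} is the closure $Q$ of a union of components of $E\setminus K$. Its \tdef{complement} $Q^c$ is the closure of $E\setminus Q$.

For an open set $B$, the \tdef{complexity} $\kappa(K,B)$ is the number of hyperplanes $H$ such that $H\cap K\cap B$ has nonempty interior in $H$. These hyperplanes cover $K\cap B$. If a PL homeomorphism $h$ is given by at most $m$ affine maps on $h^{-1}B$, then
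\begin{equation}
\label{eq:kappa}
\kappa(hK,B)\leq m\,\kappa(K,h^{-1}B).
\end{equation}
In particular, linear maps do not increase complexity, however much they distort.

\subsection{Pushing}

\begin{lemm}
\label{lemm:push}
For all $c$ and $t$ there is $t'>t$ with the following property. If $\kappa(K,B(z,t'))\leq c$, then there is a PL homeomorphism $p$, supported in $B(z,t')$ and depending only on $z$ and $K\cap B(z,t')$, such that $p(K)$ misses $B(z,t)$. It is given by at most $2d+2$ affine maps, it moves points by at most $t'$, and $p^{-1}$ is $2$-Lipschitz.
\end{lemm}

\begin{proof}
For volume reasons there is $t_1$ such that the closed $t$-neighbourhoods of $c$ hyperplanes never cover $B(z,t_1)$. Let $\beta(x)$ be a function of $\|x-z\|_\infty$ which equals $1$ on $B(z,t_1+t)$ and then decreases affinely to $0$, with Lipschitz constant at most $1/(2t_1)$. Choose $t'$ so that $B(z,t')$ contains its support. Pick $w\in B(z,t_1)$ with $B(w,t)\cap K=\emptyset$, and set $p(x)=x+\beta(x)(z-w)$.
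\end{proof}

\subsection{Straightening}

Fix a periodic triangulation $T$ which subdivides the cubes. Two cubes \emph{touch} if they have a common point.

\begin{lemm}
\label{lemm:straight}
To every wall set $K$ and every set $\cZ$ of cubes one can associate a PL homeomorphism $h$ which preserves each simplex of $T$ and has the following properties.
\begin{enumerate}
\item On a cube $Z$, the map $h$ depends only on $K$ and $\cZ$ within the cubes touching $Z$. It is the identity if none of them belongs to $\cZ$.
\item We have $\kappa(hK,B(x,1))\leq\Phi(\kappa(K,B(x,5)))$ for all $x$, where $\Phi$ is a nondecreasing function depending only on $T$, with $\Phi(c)\geq c$.
\item For each $c$ there is a periodic subdivision $\cU_c$ of $T$ such that, if $\kappa(K,\inte Z)\leq c$ for all $Z\in\cZ$, then the image of every $K$-region is a subcomplex of $\cU_c$ in the interior of $\bigcup\cZ$. The Lipschitz constant of $h^{-1}$ is then bounded in terms of $c$.
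\end{enumerate}
\end{lemm}

\begin{proof}
A \emph{task} is a pair $(Z,H)$, where $Z\in\cZ$ and $H$ is one of the hyperplanes counted by $\kappa(K,\inte Z)$. Colour the cubes by their position modulo $3$, and order the tasks by the colour of $Z$ and then by a fixed total order on hyperplanes. A cube touches at most one cube of each colour, so the tasks of different cubes of one colour do not interfere.

We maintain two isomorphic subdivisions of $T$, the \emph{source} and the \emph{target}, both initially equal to $T$. To perform $(Z,H)$, list the source edges in $Z$ whose endpoints lie strictly on opposite sides of $H$. Order them lexicographically by the midpoints of the corresponding target edges. For each of them in turn, star the source at the point where the edge crosses $H$, and star the target at the midpoint of the corresponding edge. Every new source edge has an endpoint on $H$. So from then on, each source simplex in $Z$ lies on one side of $H$. Let $h$ be the simplicial isomorphism from the final source to the final target.

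A simplex of $T$ is affected only by the tasks of the cubes that meet it, and a task splits each edge present at its start at most once. The number of pieces of the simplex is thus bounded in terms of the number of these tasks. With~\eqref{eq:kappa}, this proves (1) and (2).

Under the hypothesis of (3), only finitely many target subdivisions of a simplex can occur, up to $\Lambda_E$. Let $\cU_c$ be a periodic common subdivision of all of them. Inside the cubes of $\cZ$, a $K$-region is a union of source simplices, so its image is a subcomplex of $\cU_c$. Finally, $h^{-1}$ maps each of finitely many shapes of target simplices affinely into a set of diameter at most $1$. This bounds its Lipschitz constant.
\end{proof}

\subsection{Regrouping}

Let $\cU$ be a periodic subdivision of $T$. It may have very many simplices at a vertex, so we replace it by a handle decomposition. Let $f_j$ be the distance to the $j$-skeleton of $\cU$ in the norm $\|\cdot\|_\infty$. This is a periodic PL function. Given $t_0,\dots,t_{d-1}>0$, put $M_0=E$ and $M_{j+1}=M_j\cap\{f_j\geq t_j\}$. The \tdef{cell} of a simplex $\sigma$ of dimension $j$ is
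\[
C(\sigma)=\{x\in M_j:\operatorname{dist}_\infty(x,\sigma)\leq t_j\}\ \text{ if } j<d,
\qquad C(\sigma)=\sigma\cap M_d\ \text{ if } j=d .
\]
We choose the $t_j$ one after the other, subject to three conditions.
\begin{itemize}
\item Fact (F1) applies to $f_j$ and $t_j$, for a periodic triangulation in which $M_j$, the simplices of $\cU$ and the earlier cells are subcomplexes.
\item The cells of the $j$-simplices are pairwise disjoint and have diameter at most $2$, and $C(\sigma)$ meets only the simplices that contain $\sigma$.
\item Fix a periodic subdivision of $\cU$ on whose simplices all the $f_j$ are affine. On each of its simplices $\tau$, the functions $f_j-t_j$ that vanish at a given interior point of $\tau$ have independent linear parts.
\end{itemize}
The first two conditions hold for small $t_j$, and the third excludes finitely many values.

The third condition provides local coordinates. Let $x$ be an interior point of $\tau$, and let $s_1,\dots,s_k$ be those functions $f_j-t_j$ which vanish at $x$, in increasing order of $j$. Near $x$, each $s_i$ is the sum of a linear function of the directions along $\tau$ and a PL function of the transverse directions. A PL shear along $\tau$ therefore turns $s_1,\dots,s_k$ into coordinates, and every subcomplex of $\cU$ into a product $\R^k\times(\cdot)$. If a subcomplex $Q$ is a $d$-manifold and $x\in\partial Q$, we can choose the next coordinate $u$ so that $Q=\{u\geq0\}$. We call these \tdef{adapted coordinates}.

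Let $W$ be the union of the boundaries of the cells.

\begin{lemm}
\label{lemm:cells}
The cells are PL balls which tile $E$, and $W$ is at distance at least $t_0$ from $\Lambda_E$. There are a constant $c_0$ depending only on $d$, and $\mu\in(0,1)$ depending on the cells, such that $\kappa(W,B(x,\mu))\leq c_0$ for all $x$.
\end{lemm}

\begin{proof}
Adapted coordinates show that each $M_j$ is a manifold and that the cells tile $E$. If $\dim\sigma=j$, then $\sigma\cap M_j$ is a ball by repeated use of (F2), and $C(\sigma)$ is a ball by (F1). The cell of a vertex is the $\|\cdot\|_\infty$-ball of radius $t_0$ around it.

A point $x$ belongs to at most one cell $C(\sigma)$ for each $j=\dim\sigma<d$. Near $x$, the set $W$ lies in the boundaries of the corresponding polytopes $\sigma+[-t_j,t_j]^d$. Each of them has at most $(d+1)2^d$ vertices, so their total number of facets is bounded in terms of $d$. Periodicity gives a uniform $\mu$.
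\end{proof}

For each simplex $\sigma$ of $\cU$ choose, periodically, a $d$-simplex $\hat\sigma\supset\sigma$.

\begin{defi}
Let $\cJ$ be a set of cells with union $I$. Let $K$ be a wall set whose regions are subcomplexes of $\cU$ within distance $3$ of $I$. The \tdef{regroupings} of $K$ and of a $K$-region $Q$ are
\[
K^\cJ=\overline{K\setminus I}\ \cup\bigcup_{C\in\cJ}\partial C,
\qquad
Q^\cJ=\overline{Q\setminus I}\ \cup\bigcup_{C(\sigma)\in\cJ,\ \hat\sigma\subset Q}C(\sigma).
\]
\end{defi}

The set $Q^\cJ$ is a $K^\cJ$-region, and $Q\mapsto Q^\cJ$ commutes with unions and complements.

\begin{prop}
\label{prop:regroup}
If $Q$ is a PL $d$-manifold, then $Q^\cJ=g(Q)$ for a PL homeomorphism $g$ supported within distance $1$ of $I$. The displacement of $g$ and the Lipschitz constant of $g^{-1}$ are bounded by a constant which depends only on $\cU$ and its cells.
\end{prop}

\begin{proof}
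Colour the cells periodically with finitely many colours, so that two cells of the same colour are more than $10$ apart and come from simplices of the same dimension. Order the colours by nondecreasing dimension. We pass from $Q$ to $Q^\cJ$ one colour at a time, adding each cell of $\cJ$ to the current set $Q'$ or removing it. Only the cells $C(\sigma)$ with $\sigma\subset\partial Q$ change anything. Exchanging $Q$ and $Q^c$ if necessary, we consider the addition of such a cell, with $\dim\sigma=j$. By induction $Q'$ is a PL manifold.

We add the set $Y=C(\sigma)\cap Q^c$. Use adapted coordinates at a point of $Y$. There $Q^c\cap M_j$ is an orthant. It is defined by $s_i\geq0$ for the indices $i$ coming from dimensions below $j$, and by $u\leq0$ if the point lies on $\partial Q$. The earlier cell corresponding to $s_i$ is $\{s_1,\dots,s_{i-1}\geq0,\ s_i\leq0\}$, and it meets the orthant in the facet $s_i=0$. Near $C(\sigma)$, nothing has been changed yet inside $M_j$. Hence
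\[
G=Q'\cap Q^c\cap M_j
\]
is locally a union of facets of the orthant: the facet $u=0$ if there is one, and the facets $s_i=0$ of the cells that were added. So near $C(\sigma)$, the set $Q^c\cap M_j$ is a $d$-manifold and $G$ is a $(d-1)$-manifold. Both contain the ball $\sigma\cap M_j$.

By (F1), the sets $Y$ and $Y\cap Q'=C(\sigma)\cap G$ are balls of dimensions $d$ and $d-1$. Since $Y$ and $Q'$ have disjoint interiors, (F3) realizes the addition by a PL homeomorphism supported within distance $1/2$ of $C(\sigma)$.

Within distance $1$ of $C(\sigma)$, the set $Q'$ is a union of intersections of cells with simplices of $\cU$. Up to $\Lambda_E$ there are thus finitely many local situations, and we fix one homeomorphism for each. Those of one colour have disjoint supports. Their composition over all colours is the required $g$.
\end{proof}

\section{Redrawing}
\label{sect:redraw}

\subsection{Choice of constants}
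\label{sect:const}

We make the following choices, in this order.
\begin{enumerate}[label=(C\arabic*),itemsep=3pt]
\item Fix a convex polytope $\Delta\subset E$ with $0\in\inte\Delta$ and $A^{-1}\Delta\subset\inte\Delta$. Increase the constant $c_0$ of Lemma~\ref{lemm:cells} so that it bounds the number of facets of $\Delta$. Put $c_{m+1}=\Phi(c_m)+c_0$ and $c=c_{2n}$.

\item Put $a_e=20$. For $i=e,\dots,1$, let $a_i'$ be the radius given by Lemma~\ref{lemm:push} for the complexity $(2d+2)^{i-1}c$ and the radius $a_i$, and put $a_{i-1}=a_i+a_i'$. Let $a=100n+10\sum_ia_i'$.

\item Give each cube $Z$ of $E$ a colour $\chi(Z)\in\{0,\dots,q-1\}$, so that distinct cubes whose centres are within $10a$ have different colours. Put $\rho=20n+20$ and $L=10\rho q$. The \tdef{switching hyperplanes} of $Z$ in direction $i$ are the hyperplanes of $F$ on which the $i$-th coordinate belongs to $10\rho\chi(Z)+L\Z$. Together they cut $F$ into half-open \tdef{bricks}. Let $b(Z,y)$ be the centre of the brick containing $y$. We say that $Z$ is \tdef{$i$-critical at $y$} if $y$ is within $\rho$ of a switching hyperplane of $Z$ in direction $i$, and \tdef{critical at $y$} if this holds for some $i$.

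\item Let $\cU=\cU_{(2d+2)^ec}$, and fix its cells, together with $W$, $\mu$ and $t_0$. Let $\eta\leq\min(t_0/3,1/10)$. Consider compositions of $e$ rounds of pushes of radii $a_i$ with disjoint supports in each round, a straightening of complexity at most $(2d+2)^ec$, and a homeomorphism from Proposition~\ref{prop:regroup}. Let $\Theta>1$ bound their displacement and the Lipschitz constant of their inverse.

\item Choose $N$ so large that
\[
\lambda^N>\Theta,\qquad \lambda^{-N}a<\mu,\qquad \lambda^{-N}nL\leq1,\qquad (\Theta+a)\sum_{j\geq N}\lambda^{-j}<\eta .
\]

\item Take $\Pi$, $\psi$, $\delta$ and $D$ from Proposition~\ref{prop:marker}, and transfer them to $\R^n/\Gamma$. The lifts of the compact pieces of $D$ are called \tdef{plates}. Put $a^+=100(a+nL+\Theta/(\lambda-1))$. Take $\varepsilon$ so small that distinct plates are more than $a^+$ apart, and that $\psi$ varies by less than $\delta/10$ on sets of diameter $a^+$.
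\end{enumerate}
We make the same choices for $A^{-1}$, with $E$ and $F$ exchanged, and we take the same $\eta$, $N$, $\psi$ and $\varepsilon$ for both. We refer to this as the \emph{dual} construction.

In each $\Gamma$-orbit of plates we single out one \emph{basic} plate, which is $\varepsilon^{-1}$ times a fixed subset of $\R^n$. It carries all the structures above: cubes, triangulations, cells, bricks and rules of choice. The other plates carry their translates under $\Gamma$. We write $W_P$ for the copy of $W$ attached to the plate $P$.

\begin{rema}
The order of these choices is not circular because $c_0$ and $\Phi$ do not depend on $\cU$. The cells can therefore be made fine enough for all walls of complexity $c$, and the waiting time $N$ can be chosen afterwards.
\end{rema}

\subsection{Runs}

A \tdef{state} is a pair $(K,r)$, where $K$ is a wall set and $r:E\to F$ is a function. The value $r(x)$ names the unstable leaf which is used to take decisions at $x$. A state $(K_0,r_0)$ is \tdef{initial} if $K_0$ is some $W_P$ or the boundary of a homothetic copy of $\Delta$, and if all values of $r_0$ lie within $nL$ of some point $y_0$. We write $y_k=A^ky_0$. The point $y_0$ is used in estimates only, not in the following definition.

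\begin{defi}
\label{defi:run}
The \tdef{run} of an initial state is the following sequence of states $(K_k,r_k)$. Put $K_k^-=AK_{k-1}$ and $r_k^-=A\circ r_{k-1}\circ A^{-1}$. If $k<N$, then $(K_k,r_k)=(K_k^-,r_k^-)$.

Let $k\geq N$. A cube $Z$ of a plate $P$, with centre $z$, is \tdef{active} if $(z,r_k^-(z))\in P$ and $\psi(z,r_k^-(z))\geq0$. It is \tdef{renewed} if moreover $\psi(z,r_k^-(z))\geq2$. For each plate, we modify $(K_k^-,r_k^-)$ as follows.
\begin{enumerate}
\item For $i=1,\dots,e$ in turn, apply Lemma~\ref{lemm:push} with radius $a_i$ at the centre $z$ of every renewed cube which is $i$-critical at $r_k^-(z)$.
\item Straighten on the set of cubes within distance $10$ of an active cube.
\item Regroup along the set of cells which meet an active cube.
\item On each renewed cube $Z$, taken half-open, replace $r_k^-$ by the constant $b(Z,r_k^-(z))$.
\end{enumerate}
The result is $(K_k,r_k)$. Applying the same operations to a $K_0$-region $Q$ gives $K_k$-regions $Q_k$.
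\end{defi}

Runs commute with translations by $\Gamma$. By the choice of $a$, the outcome of (1)--(4) at a point depends only on the data within distance $a$ of it.

\begin{prop}
\label{prop:limit}
Let
\begin{itemize}
\item $(K_0,r_0)$ be an initial state,
\item $Q$ be a $K_0$-region which is a PL ball.
\end{itemize}
The run is well defined, and the sets $A^{-k}Q_k$ converge in the Hausdorff metric to a tame ball $Q^\infty$. We have $Q^\infty=\varphi(Q)$ for a homeomorphism $\varphi$ of $E$ which moves every point by less than $\eta$. If $K_0=W_P$, then the limits of the cells tile $E$.
\end{prop}

The proof rests on the next lemma. We call $(x,k)$ \tdef{marked} if $k\geq N$ and $(x,y_k)\in D$.

\begin{lemm}
\label{lemm:run}
For every $k\geq1$ the state $(K_k,r_k)$ is well defined, and the following hold.
\begin{enumerate}[label=(\alph*)]
\item The operations (1)--(4) change nothing outside $\{x:\psi(x,y_k)\geq-\delta/2\}$.
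\item We have $|r_k-y_k|\leq nL$ everywhere, and $|r_k^-(x)-y_k|\leq1$ if $(x,k)$ is marked.
\item If $(x,k)$ is marked, then $\kappa(K_k^-,B(x,a))\leq c$.
\end{enumerate}
Moreover, if $k\geq N$, then after operation (1) the wall set misses $B(z,20)$ for every renewed cube with centre $z$ which is critical at $r_k^-(z)$.
\end{lemm}

\begin{proof}
We argue by induction on $k$; the case $k<N$ is immediate. Since $|r_k^--y_k|\leq nL$, condition (C6) shows that $\psi(z,y_k)\geq-\delta/10$ at the centre $z$ of an active cube, and that active cubes of different plates are far apart. All changes occur within distance $a$ of such centres, which gives (a).

Let $(x,k)$ be marked, and put $x_j=A^{j-k}x$. Let $l<k$ be the last time at which $(x_l,l)$ is marked, or $l=0$ if there is none. Then $l\leq k-N$. By (a), nothing is changed on $B(x_j,a)$ at the times $l<j<k$. Thus $|r_k^-(x)-y_k|\leq\lambda^{-N}nL\leq1$. A renewed value is within $L\sqrt e/2$ of the previous one, and (b) follows. For the same reason,
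\[
\kappa(K_k^-,B(x,a))\leq\kappa(K_l,B(x_l,\mu)).
\]
If $l=0$, the right-hand side is at most $c_0$. If $l>0$ and $\psi(x_l,y_l)>\delta$, then all cubes near $x_l$ were active at time $l$. So $K_l$ agrees with some $W_P$ on $B(x_l,1)$, and the bound is again $c_0$. In the remaining case $|\psi(x_l,y_l)|\leq\delta$, so no push took place near $x_l$. Lemmas~\ref{lemm:straight} and~\ref{lemm:cells} then give
\[
\kappa(K_l,B(x_l,\mu))\leq\Phi\big(\kappa(K_l^-,B(x_l,a))\big)+c_0 .
\]
We repeat the argument with $(x_l,l)$ in place of $(x,k)$, going backwards along the same orbit. By Proposition~\ref{prop:marker}(2), the last case occurs at most $2n$ times in a row. Hence the complexity is at most $c_{2n}=c$, which proves (c).

It remains to check that the operations can be performed. The switching hyperplanes in direction $i$ of two cubes with different colours are at least $10\rho$ apart. By (b), the centres used in round $i$ are therefore more than $10a$ apart. So the pushes of one round have disjoint supports, and a ball of radius $a$ meets at most one of these supports. By (c) and~\eqref{eq:kappa}, the complexity is at most $(2d+2)^{i-1}c$ where round $i$ is applied, and at most $(2d+2)^ec$ on the cubes to be straightened. Lemma~\ref{lemm:straight}(3) then allows the regrouping. Finally, round $i$ clears a ball of radius $a_i$, and the later rounds move points by at most $a'_{i+1}+\dots+a'_e=a_i-20$.
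\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
By Section~\ref{sect:ops}, we have $Q_k=g_k(AQ_{k-1})$ for PL homeomorphisms $g_k$ which move points by at most $\Theta$ and have $\Theta$-Lipschitz inverses. The map $g_k$ is the identity for $k<N$, and is always supported in $\{\psi(\cdot,y_k)\geq-\delta/2\}$. Put $G_k=g_kA\cdots g_1A$. The maps $A^{-k}G_k$ converge uniformly to a map $\varphi$, with
\begin{equation}
\label{eq:shadow}
|\varphi(x)-x|<\eta,\qquad |A^k\varphi(x)-G_k(x)|\leq\Theta/(\lambda-1).
\end{equation}
By~\eqref{eq:shadow} and (C6), if $G_j(x)$ lies in the support of $g_j$, then $(A^j\varphi(x),j)$ is marked. For a given $x$, this happens for at most $k/N$ of the times $j\leq k$. So $G_k^{-1}$ is locally, hence globally, Lipschitz with constant $\Theta^{k/N}\lambda^{-k}$. This constant tends to $0$. If $\varphi(x)=\varphi(x')$, then $|G_k(x)-G_k(x')|$ is bounded by~\eqref{eq:shadow}, and so $x=x'$.

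Thus $\varphi$ is injective and proper, and it is a homeomorphism by invariance of domain. The sets $A^{-k}Q_k$ converge to $\varphi(Q)$, which is a tame ball by (F4).

Let $K_0=W_P$. At each time the regions issued from the cells cover $E$, so their limits do too. If $Q$ and $C$ are distinct cells, then $C_k\subset(Q_k)^c=G_k(Q^c)$. Hence $C^\infty\subset\varphi(Q^c)$, which misses the interior of $Q^\infty$.
\end{proof}

Since $Q\mapsto Q_k$ commutes with unions, the limit $Q^\infty$ also exists for a finite union $Q$ of cells. It is the union of their limits.

\subsection{Comparing two runs}

\begin{lemm}
\label{lemm:local}
Consider two runs, with regions $Q$ and $\tilde Q$ having limits as above. Let $x\in E$, and suppose either that $k=0$, or that $B(x,1)\times\{y_k\}\subset D$, where $y_k$ refers to the first run. If $(K_k,r_k,Q_k)$ and $(\tilde K_0,\tilde r_0,\tilde Q)$ agree on $B(x,1)$, then $A^kQ^\infty$ and $\tilde Q^\infty$ agree on $B(x,1/2)$.
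\end{lemm}

\begin{proof}
During the next $N-1$ steps, both runs only apply $A$ on the images of $B(x,1)$. At the $j$-th step, with $j\geq N$, they follow the same rule of range $a$. So the radius of the ball of agreement, pulled back by $A^{-j}$, drops by at most $a\lambda^{-j}$. By (C5) the runs agree on $A^jB(x,3/4)$ for all $j$, and we pass to the limit.
\end{proof}

The next proposition says that an old boundary never enters a new tile, even though the shape of the new tile depends on the leaf.

\begin{prop}
\label{prop:nest}
Let
\begin{itemize}
\item $U=Q^\infty$ be a limit as in Proposition~\ref{prop:limit}, and $x\in\partial U$,
\item $k\geq N$ be such that $(A^kx,y_k)$ lies in a plate $P$, with $\psi(A^kx,y_k)\geq5/2$,
\item $(W_P,\tilde r)$ be an initial state such that, on each cube $Z$ of $P$ meeting $B(A^kx,1)$, we have $\tilde r=b(Z,y_Z)$ for some $y_Z$ with $|y_Z-y_k|\leq\rho-1$.
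\end{itemize}
Then $A^kx$ is not an interior point of the limit of any cell in the run of $(W_P,\tilde r)$.
\end{prop}

\begin{proof}
Let $x'=G_k(\varphi^{-1}(x))\in\partial Q_k$. The pairs $(A^jx,j)$ with $k<j<k+N$ are not marked, so the maps $g_j$ do not move the images of $x'$ at these times. Hence $|x'-A^kx|<\eta$.

All cubes within distance $a$ of $x'$ are renewed at time $k$. In particular $K_k=W_P$ on $B(A^kx,1)$. The wall set obtained after operation (1) meets $B(x',5)$. Otherwise the straightened region would contain or miss $B(x',4)$; all the cells through $x'$ would then be added, or all removed, contradicting $x'\in\partial Q_k$.

By the last assertion of Lemma~\ref{lemm:run}, a cube $Z$ with centre $z$ which meets $B(A^kx,1)$ is thus not critical at $r_k^-(z)$. Since $|y_Z-r_k^-(z)|\leq\rho$, the points $y_Z$ and $r_k^-(z)$ lie in the same brick of $Z$. Therefore $r_k=\tilde r$ on $B(A^kx,1)$.

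On this ball, $Q_k$ agrees with a finite union $\tilde Q$ of cells. By Lemma~\ref{lemm:local}, the point $A^kx$ lies on the boundary of $\tilde Q^\infty$. This set is a union of tiles of the limit tiling, so its boundary misses the interior of every tile.
\end{proof}

\section{Main results}
\label{sect:main}

We now combine the redrawing for $A$ with the dual one. Fix a plate $P$. Below, $C$ and $Z$ denote cells and cubes of $P$ in $E$, while $C'$ and $Z'$ denote cells and cubes of $P$ in $F$. We pick points $x_C\in C$ and $y_{C'}\in C'$.

The shape of an unstable tile jumps when its leaf crosses a switching hyperplane, and similarly for stable tiles. We have to prevent the two kinds of jump from occurring at the same place. Let $Z$ be a cube with centre $z$, and consider the cubes $Z'$ which are critical at $z$ in the dual construction. By (C3), at most $d$ of their centres lie in any set of diameter $1000n$. Hence the union of the closed balls of radius $10$ around these centres has components of diameter at most $20n$. Let $\pi_Z:F\to F$ collapse each component to one of its points and fix all other points. We define $\pi_{Z'}:E\to E$ symmetrically.

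Let $r_{C'}$ be the function equal to $b(Z,\pi_Z(y_{C'}))$ on each cube $Z$. Then $(W_P,r_{C'})$ is an initial state, with $y_0=y_{C'}$. Let $U(C,C')$ be the limit of $C$ in its run, and define $S(C,C')$ symmetrically. We obtain ball rectangles
\[
R(C,C')=U(C,C')\times S(C,C').
\]
All choices are made for the basic plates and translated to the others.

\begin{prop}
\label{prop:tile}
For each plate, the rectangles $R(C,C')$ tile $\R^n$.
\end{prop}

\begin{proof}
Let $(x,y)\in\R^n$. Only the cells $C$ meeting $B(x,1)$ and the cells $C'$ meeting $B(y,1)$ give rectangles that meet $B(x,1/2)\times B(y,1/2)$. We restrict attention to these cells.

Suppose first that the restriction of $r_{C'}$ to $B(x,1)$ does not depend on $C'$. By Lemma~\ref{lemm:local}, neither does $U(C,C')\cap B(x,1/2)$, and these sets tile $B(x,1/2)$ as $C$ varies. For each fixed $C$, the sets $S(C,C')$ come from a single dual run, so they tile $B(y,1/2)$. The rectangles thus tile the product.

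Otherwise there is a cube $Z$ meeting $B(x,1)$ such that the points $\pi_Z(y_{C'})$ do not all lie in one brick of $Z$. These points are within $20n+3$ of $y$, hence so is a switching hyperplane of $Z$. It follows that $Z$ is critical at the centre of every cube $Z'$ meeting $B(y,1)$. For each such $Z'$, the map $\pi_{Z'}$ is constant on the ball of radius $10$ around the centre of $Z$, which contains all the points $x_C$. We are then in the first case with $E$ and $F$ exchanged.
\end{proof}

We call $R(C,C')$ \tdef{deep} if $(x_C,y_{C'})\in P$ and $\psi(x_C,y_{C'})\geq7/2$. The deep rectangles of all plates form a family with disjoint interiors. They lie in $\{\psi\geq3\}$ and cover $\{\psi\geq4\}$.

To deal with $\Pi$, we put two more conditions on $\varepsilon$. Let $\Delta'\subset F$ be the polytope of the dual construction.
\begin{enumerate}[label=(E\arabic*),itemsep=3pt]
\item By Proposition~\ref{prop:marker}(3), the points of $\Omega^+$ in the basic plates have finitely many $E$-coordinates, which are fixed vectors multiplied by $\varepsilon^{-1}$. We require all of them to lie within $\eta$ of $\Lambda_E$, and likewise for $\Omega^-$ and $\Lambda_F$. By Dirichlet's theorem, this holds for some arbitrarily small values of $\varepsilon$.

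\item For $p=(p_E,p_F)\in\Pi$, let $X_p=p+2s(\Delta\times\Delta')$, where $s=s_0/\varepsilon$. We fix $s_0$, independently of $\varepsilon$, so that these boxes are disjoint and their iterates of order at most $N$ in absolute value miss $D$. By Proposition~\ref{prop:marker}(3), we can also arrange that $p+(s\,\partial\Delta\times\{0\})$ misses $\Omega^+$ and that $p+(\{0\}\times s\,\partial\Delta')$ misses $\Omega^-$.

Let $p_E+U_p$ be the limit of $p_E+s\Delta$ in the run where $K_0$ is its boundary and $r_0\equiv p_F$. Define $S_p$ symmetrically. The ball $U_p$ is the image of $s\Delta$ under a homeomorphism which moves points by less than $\eta$. So for small $\varepsilon$ we have $0\in\inte U_p$, $U_p\subset2s\Delta$ and $A^{-k}U_p\subset\inte U_p$ for all $k\geq1$. Moreover, the set
\[
Y_p=p+\big(\partial U_p\times\overline{B(0,1)}\big)
\]
lies in $X_p$ and misses $\Omega^+$. We require these properties and the symmetric ones.
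\end{enumerate}

Let $Y$ be the union of the sets $Y_p$, and of the sets $\partial U\times S$ for all deep rectangles $U\times S$. It is compact modulo $\Gamma$.

\begin{lemm}
\label{lemm:orbit}
\begin{enumerate}
\item If $\xi\in Y$, $k\geq1$, and $A^k\xi$ lies in a deep rectangle $U'\times S'$, then $A^k\xi\in\partial U'\times S'$.
\item The set $\bigcup_{k\geq0}A^kY$ is at positive distance from $\Pi$.
\end{enumerate}
\end{lemm}

\begin{proof}
Write $\xi=(x,y)$. The point $x$ lies on the boundary of a limit of some run, and $|y-y_0|\leq3$ for this run. The first $N-1$ iterates of $Y$ miss $D$, so $k\geq N$ and $|A^ky-y_k|\leq1$. Let $U'\times S'=R(C,C')$. Since $A^ky\in S'$, we have $|y_{C'}-y_k|\leq4$, and hence
\[
|\pi_Z(y_{C'})-y_k|\leq20n+4\leq\rho-1
\]
for every cube $Z$. Proposition~\ref{prop:nest} applies with $\tilde r=r_{C'}$ and proves (1).

Next, $Y$ misses $\Omega^+$. For the sets $Y_p$ this is part of (E2). If $U\times S$ is a deep rectangle of $P$, then $\partial U$ lies within $\eta$ of $W_P$. On the other hand, by (E1), the $E$-coordinates of $\Omega^+\cap P$ lie within $\eta$ of the lattice of $P$, which is at distance at least $t_0\geq3\eta$ from $W_P$.

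By compactness there is $k_1$ such that every point of $Y$ has an iterate of order between $1$ and $k_1$ in $\{\psi>4\}$. By (1), that iterate belongs to $Y$ again. So the set in (2) equals $Y\cup\dots\cup A^{k_1}Y$, and is compact modulo $\Gamma$. Each of its points has a later iterate in $D$, so it misses $\Pi$.
\end{proof}

We can now prove our main result.

\begin{theo}
\label{theo:main}
Let $n\geq2$.
\begin{enumerate}
\item Every hyperbolic automorphism of $\T^n$ has Markov partitions of arbitrarily small diameter, in which each rectangle is the product of a tame ball of the unstable space and a tame ball of the stable space.
\item Every Anosov diffeomorphism of $\T^n$ has Markov partitions of arbitrarily small diameter, in which the rectangles and their stable and unstable slices are homeomorphic to closed balls.
\end{enumerate}
\end{theo}

\begin{proof}
Let $m$ be a large common multiple of the periods in $\Pi$. Choose one point in each orbit of $\Pi$ on the torus, and for each lift $p$ of a chosen point put
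\[
R_p=p+\big(A^{-m}U_p\times A^mS_p\big)\subset X_p .
\]
This ball rectangle is a neighbourhood of $p$, and its diameter tends to $0$ as $m$ grows. Let $\cR$ consist of the deep rectangles and the rectangles $R_p$. Their interiors are disjoint. We check the hypotheses of Proposition~\ref{prop:tower}.

For the first one it suffices, by symmetry, to treat forward iterates. By Lemma~\ref{lemm:orbit}, if $m$ is large, then no set $A^kY$ with $k\geq0$ meets a rectangle $R_p$, and no set $A^kY$ with $k\geq1$ meets the interior of a deep rectangle. This settles the boundaries of the deep rectangles. For $R_p$ we have to consider
\[
A^kp+\big(A^{k-m}\partial U_p\times A^{k+m}S_p\big).
\]
If $k\geq m$ and $m$ is large, this set lies in $A^{k-m}Y$. For $k=m$ it also lies in a translate of $X_p$, which misses $D$. So it misses the interiors of all members of $\cR$. If $1\leq k<m$, it lies in the box $X_{A^kp}$. This box meets a member of $\cR$ only if $A^kp\equiv p$ modulo $\Gamma$, and that member is then $R_{A^kp}$. But $A^{k-m}\partial U_p$ misses $A^{-m}U_p$, because $A^{-k}U_p\subset\inte U_p$.

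For the second hypothesis, a point either has a positive iterate in $\{\psi>4\}$, or lies in $\Omega^+$. In the latter case its orbit converges to an orbit of $\Pi$, and enters the interior of some $R_p$. By compactness of the torus, the time needed is bounded.

Proposition~\ref{prop:tower} gives a Markov partition into ball rectangles. For large $m$ all their factors have diameter at most $3$, and hence at most $3\varepsilon$ once the torus is scaled back to $\T^n$. Since $\varepsilon$ can be arbitrarily small, Statement~(1) is proved.

By the theorem of Franks and Manning~\cite{Fra69,Man74}, every Anosov diffeomorphism of $\T^n$ is topologically conjugate to a hyperbolic automorphism. The conjugacy preserves local stable and unstable sets, so Statement~(2) follows from Statement~(1).
\end{proof}

\section{Conclusion}

The non-smoothness theorems of Bowen and Cawley therefore have no topological counterpart: the boundaries of Markov rectangles may be forced to be irregular, but they can always be taken to be spheres. The proof is insensitive to complex eigenvalues, Jordan blocks and unequal expansion rates, because it measures walls by a count of hyperplanes that linear maps preserve.

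Our statement concerns the rectangles one at a time. We do not control the intersections of neighbouring rectangles, so we do not claim a full Markov cell structure in the sense of~\cite{FJ93}. The construction also uses a very large number of rectangles, and we do not know how few balls suffice for a given matrix.

Finally, we used that the stable and unstable holonomies are translations. It would be interesting to extend the theorem to Anosov diffeomorphisms of other manifolds and to Anosov flows, where the irregularity of Markov partitions is a known source of difficulty~\cite{BW20}.

\end{document}
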